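\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HF}{\mathit{HF}^{\mathrm{loc}}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The Hofer--Zehnder conjecture and torus actions]{The Hofer--Zehnder conjecture for Fano manifolds with a torus action with isolated fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a smooth complex projective variety on which a torus acts with finitely many fixed points, and let $\omega$ be a K\"ahler form. Suppose that $M$ is Fano or that $(M,\omega)$ is semipositive. We show that a Hamiltonian diffeomorphism with more than $\chi(M)$ fixed points, counted homologically, has infinitely many periodic points. This settles the homological Hofer--Zehnder conjecture for all coadjoint orbits of compact Lie groups. Along the way we prove, with no positivity assumption, that the big quantum cohomology of $M$ is generically semisimple.
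\end{abstract}

\maketitle

\section{Introduction}

Local Floer homology assigns a finite-dimensional $\Z/2$-graded vector space $\HF(\phi,x;\F)$ to an isolated fixed point $x$ of a Hamiltonian diffeomorphism $\phi$ and a field $\F$; see \cite{GG}. Its Euler characteristic is the Lefschetz index of $x$, and it has dimension one when $x$ is nondegenerate. If $\phi$ has finitely many fixed points, put
\[
N(\phi)=\sum_{x\in\Fix\phi}\dim \HF(\phi,x;\Q).
\]
Motivated by Franks' theorem on the two-sphere \cite{Fr}, Hofer and Zehnder conjectured that a Hamiltonian diffeomorphism of a closed symplectic manifold $M$ with more fixed points than the Arnold conjecture requires has infinitely many periodic points \cite[p.~263]{HZ}. We consider the homological form of the conjecture \cite{Sh}, in which the hypothesis is $N(\phi)>\dim H^*(M;\Q)$.

Progress on this problem has come from Smith theory. Hendricks \cite{He} presented the Floer theory of $\phi^2$ as a problem with an involution whose fixed part is the Floer theory of $\phi$. Using Seidel--Smith localization \cite{SS}, she deduced a rank inequality between the two. Seidel \cite{Se2} and Shelukhin--Zhao \cite{SZ} obtained such inequalities without her hypothesis on the polarization, the latter for all primes. Shelukhin \cite{Sh} then proved the conjecture for monotone manifolds with semisimple small quantum cohomology. Atallah and Lou \cite{AL} replaced monotonicity by semipositivity, and Bai and Xu \cite{BX} treated toric manifolds. Other approaches and further developments appear in \cite{Al,CGG,BSWX}.

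Every example known to us of a Hamiltonian diffeomorphism with finitely many periodic points lives on a manifold carrying a circle action with isolated fixed points. Such manifolds are therefore the natural setting for the conjecture. Their small quantum cohomology need not be semisimple, however. It already fails to be so for the isotropic Grassmannians $IG(2,2k)$ with $k\geq3$ \cite{CP}. Our aim is to derive the conjecture from the existence of the action.

We make the following assumptions. The manifold $M$ is a connected smooth projective variety of complex dimension $n\geq 1$, on which an algebraic torus acts with finitely many fixed points. The form $\omega$ is any K\"ahler form. By \cite{BB}, the group $H^*(M;\Z)$ is free of rank $r=\chi(M)$ and lies in even degrees. Recall that $(M,\omega)$ is \emph{semipositive} if no spherical class of positive area has $3-n\leq c_1<0$. The diffeomorphism $\phi$ is not assumed to have any relation to the torus action.

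\begin{theorem}\label{thm:main}
Suppose that $M$ is Fano or that $(M,\omega)$ is semipositive. Let $\phi$ be a Hamiltonian diffeomorphism with finitely many fixed points and $N(\phi)>\chi(M)$. Then $\phi$ has a point of minimal period $p$ for every sufficiently large prime $p$.
\end{theorem}

Since a nondegenerate fixed point contributes one to $N(\phi)$, we obtain the following.

\begin{corollary}
On such a manifold, a Hamiltonian diffeomorphism with more than $\chi(M)$ nondegenerate fixed points has infinitely many periodic points.
\end{corollary}

The positivity hypothesis holds automatically when $n\leq3$. It also holds in the homogeneous case.

\begin{corollary}
The homological Hofer--Zehnder conjecture holds for every coadjoint orbit of a compact connected Lie group.
\end{corollary}

\begin{proof}
The orbit is a flag variety $G/P$, and its symplectic form is K\"ahler. Flag varieties are Fano, and a maximal torus acts on them with finitely many fixed points.
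\end{proof}

The proof of Theorem \ref{thm:main} has two ingredients. To state the first, fix a prime $p$, a number $L>0$, and a list $b=(b_1,\dots,b_m)$ of homogeneous classes of positive degree in $H^*(M;\Z)$, possibly with repetitions. Let
\[
B=\F_p[\epsilon_1,\dots,\epsilon_m][T^c:c\in\R_{\geq0}]\big/\big(\epsilon_1^2,\dots,\epsilon_m^2,\,T^L\big).
\]
For $I\subset\{1,\dots,m\}$ write $\epsilon_I=\prod_{i\in I}\epsilon_i$. We give $A=H^*(M;\Z)\otimes B$ the deformed quantum product
\begin{equation}\label{eq:product}
(\alpha*\beta,\gamma)=\sum_{I}\sum_{d}\epsilon_I\,T^{\omega(d)}\big\langle\alpha,\beta,\gamma,(b_i)_{i\in I}\big\rangle_d .
\end{equation}
Here $(\,,)$ is the Poincar\'e pairing and the brackets are genus zero Gromov--Witten invariants. Under either positivity hypothesis these are integers \cite{RT,MS}, and they agree with the algebraic invariants \cite{LT,Si}. Fix a homogeneous basis $a_1,\dots,a_r$ of $H^*(M;\Z)$, with dual basis $a^1,\dots,a^r$. The diagonal class is $\Delta=\sum_j a_j\otimes a^j$.

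\begin{proposition}\label{prop:module}
Suppose that $M$ is Fano or that $(M,\omega)$ is semipositive. Let $\phi$ have finitely many fixed points, and fix $b$ and $L$. If $p$ is a sufficiently large prime and $\Fix\phi^p=\Fix\phi$, then the free $B$-module
\[
V=\bigoplus_{x\in\Fix\phi}\HF_{\mathrm{even}}(\phi^p,x;\F_p)\otimes B
\]
has the structure of a unital $A$-module for which
\[
\Delta\cdot(v\otimes w)=\Delta\cdot(w\otimes v)\qquad\text{for all }v,w\in V.
\]
\end{proposition}

The proof follows the scheme of \cite{He}. The group $\Z/p$ acts on the Floer cylinders of $\phi^p$, the fixed cylinders are those of $\phi$, and the difficulty is to make the fixed cylinders regular in the normal directions. In \cite{He} this is achieved by a stable normal trivialization. Here we work below a fixed energy and let $p$ grow. The only fixed cylinders that remain are then very small, and normal regularity is automatic. All other cylinders cancel modulo $p$, even when they are required to meet cycles representing the classes $b_i$.

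The relation in Proposition \ref{prop:module} bounds the rank of $V$ when $A$ is close enough to being semisimple. Our second ingredient provides a suitable $b$.

\begin{theorem}\label{thm:semisimple}
Let $M$ be any smooth projective variety on which a torus acts with finitely many fixed points. Then the big quantum cohomology of $M$ is generically semisimple.
\end{theorem}

The statement concerns ordinary quantum cohomology; its equivariant analogue is an immediate consequence of localization. For flag varieties it is a well-known expectation arising from Dubrovin's conjecture. It was proved for toric varieties by Iritani \cite{Ir1}, for $IG(2,2k)$ in \cite{GMS,CMPS}, and for coadjoint varieties by Perrin and Smirnov \cite{PS}. The mirror theorem for big quantum cohomology of flag varieties in \cite{HLYZZ} is closely related.

Section 2 contains the Floer theory and the proof of Proposition \ref{prop:module}. In Section 3 we prove Theorem \ref{thm:semisimple}, deduce Theorem \ref{thm:main}, and close with a remark on what remains open.

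\section{Floer cylinders of a prime iterate}

In this section $\phi$, $b$ and $L$ are fixed, and one of the positivity hypotheses is in force. We use the standard compactness, gluing and orientation theory for Floer's equation \cite{HS,PSS,MS}. Incidence conditions in Hamiltonian Floer theory are treated by Usher \cite{Us}. Because $\epsilon_i^2=0$, each of our cycles is used at most once, so all counts are integers.

\subsection{Floer's equation with incidence conditions}

Let $H\colon\R/\Z\times M\to\R$ generate $\phi$, with $\omega(\cdot,X_H)=dH$. We identify a fixed point $x$ with its orbit $x(t)$. Represent the Poincar\'e dual of $b_i$ by a pseudocycle $Z_i$. We choose these in general position, so that any subfamily of the $Z_i$, or of the manifolds covering their limit sets, meets transversely. Since each $Z_i$ has codimension at least two, we may also assume that its closure misses the orbits $x$.

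The letter $J$ denotes a loop $J_t$, $t\in\R/\Z$, of compatible almost complex structures close to the integrable one. For generic $J$, no $J_t$-holomorphic sphere has negative Chern number. In the Fano case this is because $J_t$ is tamed by a K\"ahler form in the class $c_1$, and in the semipositive case it is a dimension count \cite{HS}. By Gromov compactness, nearby structures have the same property for spheres of area at most $L$. We consider only spheres and trees of spheres of area at most $L$.

Our curves will carry marked points $z_i$ which are mapped to $Z_i$. In a Gromov limit, one of the following may appear at a point of the curve:
\begin{itemize}
\item a nonconstant tree of spheres, carrying marked points $z_i$, $i\in I$;
\item a collision of marked points $z_i$, $i\in I$, with $|I|\geq2$;
\item a single marked point mapped to the limit set of its pseudocycle.
\end{itemize}
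We call these \emph{defects}. The \emph{excess} of a defect is its contribution to the virtual dimension, namely the even integer
\[
k=2c_1+\sum_{i\in I}(2-\deg b_i).
\]
Its \emph{position} is the pair $(t,q)\in\R/\Z\times M$, where $J_t$ is the structure in use and $q$ is the image of the point of attachment. Passing to the underlying simple tree does not increase the excess. So for generic $J$, the dimension formulas of \cite[Chapter 6]{MS} give:
\begin{equation}\label{eq:defect}
\parbox{0.8\textwidth}{The positions of the defects of excess $k$ are covered by regular moduli spaces of simple defects, of dimension at most $2n+k-3$.}
\end{equation}
The orbits form a one-dimensional submanifold of $\R/\Z\times M$. We may therefore fix a generic loop $J^1$ for which every defect positioned on an orbit has excess at least $4$.

\begin{lemma}\label{lem:hbar}
There is $\hbar>0$ with the following property. Suppose that $(G^\nu,J^\nu)\to(H,J^1)$ in $C^\infty$, and that $u^\nu\colon\R\times\R/\Z\to M$ are Floer cylinders for $(G^\nu,J^\nu)$ of energy at most $\hbar$. Then a subsequence converges to a trivial cylinder $x(t)$, uniformly in $C^1$ on all of $\R\times\R/\Z$.
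\end{lemma}

\begin{proof}
Suppose first that the energies tend to zero. There is no bubbling, so every sequence of translates of the $u^\nu$ subconverges to a solution of energy zero, that is, to an orbit. There are finitely many orbits and $\R$ is connected, so the conclusion follows.

A finite energy cylinder for $(H,J^1)$ which stays close to $x$ is asymptotic to $x$ at both ends and is homotopic to the trivial cylinder. It therefore has energy zero. Hence we can choose $\hbar>0$ smaller than the energy of every nontrivial cylinder for $(H,J^1)$ and of every nonconstant $J^1_t$-holomorphic sphere. With this choice, the argument of the first paragraph applies to every sequence of energy at most $\hbar$.
\end{proof}

From now on $p$ is an odd prime such that $\Fix\phi^p=\Fix\phi$ and
\begin{equation}\label{eq:p}
\parbox{0.8\textwidth}{$p\hbar>L+1$, and no eigenvalue of $d\phi$ at a fixed point is a primitive $p$th root of unity.}
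\end{equation}
Condition \eqref{eq:p} excludes only finitely many primes. Let $(G,J)$ be a \emph{one-periodic} pair close to $(H,J^1)$, such that the one-periodic orbits of $G$ are nondegenerate. How close it must be will depend on $p$. A \emph{cylinder} now means a finite energy solution of Floer's equation for $(G,J)$ on $C=\R\times\R/p\Z$. We call a cylinder \emph{local} if it is one-periodic in $t$ and its energy on $C$ is at most $L+1$.

A \emph{surface} is a Riemann surface $S$, possibly disconnected, with the following data: cylindrical ends modelled on the two halves of $C$, called inputs and outputs; finitely many base points; and a smooth map $\vartheta\colon S\to\R/p\Z$ equal to $t$ on the ends. On $S$ we consider the equation
\begin{equation}\label{eq:floer}
\big(du-X_{G_\vartheta}\otimes d\vartheta-X_K\big)^{0,1}=0 .
\end{equation}
Here $K$ is a small compactly supported one-form on $S$ with values in $C^\infty(M)$. The almost complex structure is a small, compactly supported, domain-dependent perturbation of $J_{\vartheta}$. Only finitely many surfaces and one-parameter families of surfaces will occur. The families may stretch a neck or degenerate to a node.

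Write $E(u)$ for the geometric energy of a solution. Its asymptotic orbits are close to orbits of $H$, so we may attach short cylinders to obtain a map $\bar u$ asymptotic to orbits of $H$. Put
\[
e(u)=\int_S(\vartheta,\bar u)^*(\omega-dH\wedge dt).
\]
This number is a homotopy invariant, and it is additive under gluing.

\begin{lemma}\label{lem:local}
If $(G,J)$ is close enough to $(H,J^1)$ and the perturbations in \eqref{eq:floer} are small enough, then the following hold.
\begin{enumerate}
\item[(a)] Every $p$-periodic orbit of $G$ is one-periodic, and is nondegenerate as a $p$-periodic orbit.
\item[(b)] A local cylinder has $e=0$ and misses the closures of the $Z_i$. Every defect positioned on it has excess at least $4$. If it is regular on $\R\times\R/\Z$, then it is regular on $C$.
\item[(c)] Every cylinder and every solution of \eqref{eq:floer} has $e(u)\geq0$ and $|E(u)-e(u)|\leq1$.
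\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\psi$ be the time-one map of $G$. A fixed point $q$ of $\psi^p$ is close to some $x\in\Fix\phi^p=\Fix\phi$. In a chart around $x$,
\[
0=\sum_{j=0}^{p-1}\big(\psi^j(\psi(q))-\psi^j(q)\big)=\Big(\sum_{j=0}^{p-1}d\phi_x^{\,j}+o(1)\Big)(\psi(q)-q).
\]
The matrix is invertible by \eqref{eq:p}, so $\psi(q)=q$. No eigenvalue of $d\psi_q$ equals $1$, by the choice of $G$. None is a primitive $p$th root of unity, by continuity.

(b) Over one period a local cylinder has energy less than $\hbar$. By Lemma \ref{lem:hbar} it is uniformly $C^1$-close to an orbit $x$. This gives the first assertion. The second follows from Gromov compactness and the choice of $J^1$.

The linearized operator on $C$ commutes with the rotation action of $\Z/p$. On invariant sections it is the linearized operator on $\R\times\R/\Z$. On the complementary summand it is close, as an operator $W^{1,2}\to L^2$, to $\partial_s+\mathsf A$, where $\mathsf A$ is the self-adjoint asymptotic operator of $x$ in period $p$. The kernel of $\mathsf A$ is $\ker(d\phi_x^p-1)$, which equals $\ker(d\phi_x-1)$ by \eqref{eq:p}. It thus consists of invariant loops. So $\mathsf A$, and hence $\partial_s+\mathsf A$, is invertible on the complementary summand. The same is true of any nearby operator.

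(c) By Stokes' theorem, $E-e$ tends uniformly to zero as the data approach the unperturbed ones. Suppose that $e(u^\nu)<0$ along such a sequence of data. Then $E(u^\nu)\to0$. Apply the first paragraph of the proof of Lemma \ref{lem:hbar} on the ends, the necks and the compact parts. It shows that on each component $u^\nu$ is uniformly close to $x\circ\vartheta$ for some orbit $x$, or to a constant if the component is a sphere with $\vartheta=0$. These are the only closed components we use. By homotopy invariance $e(u^\nu)=0$, a contradiction.
\end{proof}

\subsection{The cyclic symmetry}

Since $(G,J)$ is one-periodic, $\Z/p$ acts on cylinders by $u\mapsto u_j$, where $u_j(s,t)=u(s,t+j)$. By Lemma \ref{lem:local}(a) the action preserves asymptotic orbits. The next two lemmas achieve transversality without breaking this symmetry. They adapt the method of Floer, Hofer and Salamon \cite{FHS}; compare the treatment of involutions by Khovanov and Seidel \cite{KS}.

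\begin{lemma}\label{lem:free}
Let $u$ be a nonlocal cylinder with $e(u)<L$ and limits $y_\pm$. Then $u_j$ is not a translate of $u$ for any $j\neq0$ in $\Z/p$. Moreover, there is an open dense set of points $(s_0,t_0)$ such that
\begin{itemize}
\item $\partial_su(s_0,t_0)\neq0$ and $u(s_0,t_0)\neq y_\pm(t_0)$;
\item $u_j(s,t_0)=u(s_0,t_0)$ only when $j=0$ and $s=s_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $E(u)\leq L+1$, so $u$ is not one-periodic, and in particular it is not trivial. Suppose that $u(s,t)=u(s+c,t+j)$ with $j\neq0$. Iterating gives $u(s,t)=u(s+pc,t)$. The energy is finite and positive, so $c=0$. As $j$ generates $\Z/p$, the cylinder is then one-periodic, which is a contradiction.

By \cite[Section 4]{FHS}, the zeros of $\partial_su$ are discrete, and the set $R$ of points satisfying the listed conditions for $j=0$ is open and dense. For $j\neq0$ let $R_j\subset R$ be the set where $u(s,t)\in u_j(\R,t)$. It is closed in $R$, because $u(s,t)\neq y_\pm(t)$ there. We must show that it has empty interior.

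Otherwise choose an interior point $(s_0,t_0)$ such that $\partial_su_j$ has no zero on $\R\times\{t_0\}$. There are finitely many $s'$ with $u_j(s',t_0)=u(s_0,t_0)$. Near $(s_0,t_0)$, the embedded surface $\{(t,u(s,t))\}$ is therefore covered by finitely many closed embedded discs in $\{(t,u_j(s,t))\}$. One of these discs contains an open piece of it. So on some open set $u(s,t)=u_j(g(s,t),t)$ with $g$ smooth. Substituting in Floer's equation gives
\[
(\partial_sg-1)\,\partial_su_j+(\partial_tg)\,J_t\,\partial_su_j=0 .
\]
Thus $g=s+c$. By unique continuation $u_j$ is a translate of $u$, which we have excluded.
\end{proof}

A \emph{marked solution of type $I$} is a solution $u$ together with distinct points $z_i$, $i\in I$, of its domain and points of the $Z_i$ lying over the $u(z_i)$. Its virtual dimension is $\operatorname{ind}u+\sum_{i\in I}(2-\deg b_i)$. When defects are present we add their excesses. For cylinders, dimensions are taken before dividing by translation.

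\begin{lemma}\label{lem:regular}
For generic one-periodic $J$, all marked cylinders with $e<L$ are regular. Such a cylinder with at least one defect attached has virtual dimension at least $3$.
\end{lemma}

\begin{proof}
For generic $J$ all solutions on $\R\times\R/\Z$ are regular \cite{FHS}. By Lemma \ref{lem:local}(b), local cylinders are then regular, so they have nonnegative index. They carry no marked points, and each defect adds at least $4$.

Now let $u$ be nonlocal. Let $w_1,\dots,w_l$ be the distinct points of $C$ which carry marked points or simple defects. Consider the universal space of such configurations, with $J$ varying. We restrict to the open subset on which each defect is regular for $J$; by \eqref{eq:defect} this loses nothing for generic $J$.

Choose $(s_0,t_0)$ as in Lemma \ref{lem:free}, with $t_0$ different modulo $1$ from the $t$-coordinates of the $w_i$. Take variations of $J$ supported near $(t_0,u(s_0,t_0))\in\R/\Z\times M$. They do not affect the defects, and they affect the equation for $u$ only near $(s_0,t_0)$. Restrict the universal linearized operator to these variations and to sections vanishing at all the $w_i$. As in \cite{FHS} and \cite[Section 3.4]{MS}, an element of its cokernel vanishes near $(s_0,t_0)$, and hence everywhere by unique continuation. So the universal space, including all incidence conditions at the $w_i$, is cut out transversely.

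The Sard--Smale theorem now gives regularity for generic $J$. By \eqref{eq:defect}, a configuration with a defect gives a point of a manifold whose dimension is at most the virtual dimension minus $2$. Translation acts freely on this manifold, so the virtual dimension is at least $3$.
\end{proof}

Fix such a $J$. Let $\CF_0$ be the $\F_p$-vector space generated by the orientation lines of the $p$-periodic orbits of $G$, and put $\CF=\CF_0\otimes B$. An orbit is even if its Lefschetz index is $+1$, and odd otherwise. Define $\partial$ by counting marked cylinders of virtual dimension one modulo translation, with weight $\pm\epsilon_IT^{e(u)}$. Only cylinders with $e<L$ contribute. The count is finite by Lemma \ref{lem:regular} and Gromov compactness.

\begin{lemma}\label{lem:localization}
We have $\partial=\partial_0\otimes1$ for a differential $\partial_0$ on $\CF_0$, and
\[
H(\CF,\partial)\cong\bigoplus_{x\in\Fix\phi}\HF(\phi^p,x;\F_p)\otimes B .
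\]
\end{lemma}

\begin{proof}
The group $\Z/p$ acts on the marked cylinders being counted. It preserves $I$, $e$ and the limits. Since $p$ is odd, it acts trivially on the orientation lines of the limits, and so it preserves signs. By Lemma \ref{lem:free} it acts freely on the nonlocal cylinders modulo translation. Their total contribution is therefore zero in $\F_p$. The local cylinders have $I=\emptyset$ and $e=0$, and they define $\partial_0$.

By definition, $\HF(\phi^p,x;\F_p)$ is computed from the orbits and cylinders of $(G,J)$ in an isolating neighbourhood of $x$. We take this neighbourhood to be invariant. The nonlocal cylinders in it cancel for the same reason. So $(\CF_0,\partial_0)$ is the direct sum of the local Floer complexes.
\end{proof}

\subsection{Double covers of the cylinder and the proof of Proposition \ref{prop:module}}

Let $S$ be a surface with $l$ base points, and let $Y$ be a pseudocycle of even codimension in $M^l$. Count the rigid marked solutions of \eqref{eq:floer} whose values at the base points lie on $Y$, with weight $\pm\epsilon_IT^{e(u)}$. For generic data this defines a map
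\[
\Phi(S,Y)\colon\CF^{\otimes\mathrm{inputs}}\to\CF^{\otimes\mathrm{outputs}},
\]
with Koszul signs for reordering ends. By Lemma \ref{lem:localization}, the homology of a tensor power of $\CF$ is the tensor power of its homology. We identify pseudocycles up to bordism with integral homology classes \cite{Zi}, and these with their Poincar\'e duals.

\begin{lemma}\label{lem:tqft}
The map $\Phi(S,Y)$ is an even chain map. On homology it depends only on the class of $Y$, additively, and on $S$ up to deformation. The following hold on homology.
\begin{enumerate}
\item[(a)] Disjoint union corresponds to tensor product, and gluing an output of one surface to an input of another corresponds to composition.
\item[(b)] If $S'$ is obtained from $S$ by a connected sum at two base points near which $\vartheta=0$, then $\Phi(S',Y)=\Phi(S,Y\times\Delta)$.
\item[(c)] The cylinder $C$ with one base point and $Y=M$ gives the identity. The sphere with $\vartheta=0$, three base points and $Y=\alpha\times\beta\times\gamma$ gives $(\alpha*\beta,\gamma)$.
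\end{enumerate}
\end{lemma}

\begin{proof}
Apart from (c), each identity comes from counting the ends of a one-dimensional moduli space, as in \cite{PSS} and \cite[Chapters 10--12]{MS}. We must check that our special choice of $J$ produces no additional ends when $e<L$.

A Gromov--Floer limit consists of a solution on $S$, or on the limiting surface, and finitely many cylinders, all possibly with defects. By Lemma \ref{lem:local}(c) each of these pieces has $e<L$, so Lemma \ref{lem:regular} applies to the cylinders. Each cylinder, other than a trivial one without defects, contributes at least $1$ to the virtual dimension. It contributes at least $3$ if it has a defect.

On $S$ the perturbations are subject to no symmetry. Varying $K$ makes the universal moduli space regular, and makes evaluation at any finite set of distinct points a submersion. For generic data and $Y$, configurations with defects therefore have codimension at least $2$. Here a tree at a node is treated as a single tree with two points of attachment. The general position of the $Z_i$ takes care of marked points which run into the node.

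Consequently the zero-dimensional spaces are finite. A one-dimensional space has only the ends coming from the boundary of the parameter space or bordism, and those at which one rigid marked cylinder breaks off. In every degeneration $I$ splits as a disjoint union and $e$ is additive, which matches the multiplication in $B$. The gluing theorems now give the identities up to chain homotopy.

For the first part of (c), use the translation-invariant data. The only rigid solutions are the trivial cylinders, and they carry no marked points. The counts on the sphere are the mixed invariants of \cite{RT} with three fixed points, which are the Gromov--Witten invariants in \eqref{eq:product}. In the Fano case we may regard them as invariants of the monotone K\"ahler form, which tames all our almost complex structures.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:module}]
Take $p$ odd and satisfying \eqref{eq:p}. By Lemma \ref{lem:localization}, $V$ is the even part of $H(\CF)$. Give $C$ the base point $(0,0)$, and deform $\vartheta=t$ in a small disc so that it vanishes near this point. Let $\mu(\alpha)$ be the endomorphism of $V$ induced by $\Phi(C,\alpha)$, extended $B$-linearly to $\alpha\in A$. Then $\mu(1)$ is the identity.

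A cylinder with two base points can be obtained by gluing two copies of $C$ end to end. Up to deformation, it can also be obtained as the connected sum of $C$ and a sphere with three base points. Lemma \ref{lem:tqft} gives
\[
\mu(\alpha)\mu(\beta)=\sum_j(\alpha*\beta,a^j)\,\mu(a_j)=\mu(\alpha*\beta).
\]
So $V$ is a unital $A$-module.

For $0<\theta<p$, slit two copies of $C$ along $\{0\}\times[0,\theta]$ and reglue them crosswise. The result $S_\theta$ is a double cover of $C$ branched at two points, and is a sphere with two inputs and two outputs. We pull $\vartheta$ back from $C$. As $\theta\to0$, the surface degenerates to two copies of $C$ joined at their base points. By Lemma \ref{lem:tqft}(a) and (b), it therefore induces
\[
v\otimes w\mapsto\sum_j\mu(a_j)v\otimes\mu(a^j)w=\Delta\cdot(v\otimes w).
\]
As $\theta\to p$ the branch points collide again. The limit is the same nodal surface, except that each input now lies on the same sheet as the other output. So $S_\theta$ also induces $v\otimes w\mapsto\Delta\cdot(w\otimes v)$. There is no sign, since $v$ and $w$ are even. The two maps agree because the induced map does not depend on $\theta$.
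\end{proof}

The last relation is a form of the associativity of the pair-of-pants products for a map and its inverse. That associativity also underlies Shelukhin's bound on the boundary depth \cite{Sh}.

\section{Existence of a semisimple deformation}

We first prove Theorem \ref{thm:semisimple}, for which no positivity is assumed. A generic one-parameter subgroup of the torus has the same fixed points, so we may suppose that the torus is $\C^\times$. Write $H^*_{\C^\times}(\mathrm{pt};\C)=\C[\lambda]$. The equivariant cohomology of $M$ is free over $\C[\lambda]$, with a basis $\tilde a_1,\dots,\tilde a_r$ lifting $a_1,\dots,a_r$. Let $\C[[Q]]$ be the completed monoid ring of effective curve classes. It is a domain, since $H_2(M;\Z)$ is torsion-free.

Put $\tau=\sum\tau^i\tilde a_i$ and $\partial_i=\partial/\partial\tau^i$. Let $A_i$ be the matrix of big equivariant quantum multiplication by $\tilde a_i$ at $\tau$. Its entries lie in $\C[\lambda][[Q]][[\tau]]$, and
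\begin{equation}\label{eq:flat}
[A_i,A_j]=0,\qquad\partial_iA_j=\partial_jA_i .
\end{equation}
Setting $\lambda=0$ gives the ordinary big quantum product, and setting $Q=0$ gives the equivariant cup product. Let
\[
\widetilde D=\det\big(\tr(A_iA_j)\big),\qquad D=\widetilde D|_{\lambda=0}.
\]
Generic semisimplicity means that big quantum cohomology is semisimple over the fraction field of $\C[[Q]][[\tau]]$. This is equivalent to $D\neq0$.

We will use shift operators. They lift Seidel's representation \cite{Se1} to equivariant quantum cohomology and were introduced in \cite{OP,BMO}. We need Iritani's version for the big product, applied to the cocharacters $\pm1$.

\begin{theorem}[{\cite[Section 3, Theorem 3.14 and Corollary 3.15]{Ir2}}]\label{thm:shift}
There are $\C[z][[Q]][[\tau]]$-linear endomorphisms $\mathbb S_\pm$ of $H^*_{\C^\times}(M;\C)[z][[Q]][[\tau]]$ such that
\begin{enumerate}
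\item[(a)] $\mathbb S_\pm(f(\lambda)\alpha)=f(\lambda\mp z)\,\mathbb S_\pm(\alpha)$ for every polynomial $f$;
\item[(b)] $\mathbb S_\pm$ commutes with $z\partial_i+A_i$ for every $i$;
\item[(c)] $\mathbb S_+\mathbb S_-$ is multiplication by a monomial $Q^d$.
\end{enumerate}
\end{theorem}

It is a familiar principle that the logarithm of the Seidel element is conjugate to $\lambda$; see for instance \cite{Te}. We regard this logarithm as a vector field in the variables $\tau$, in the spirit of \cite{HM}. This lets us trade a change of $\lambda$ for a change of $\tau$.

Let $\mathbb K$ be an algebraic closure of the fraction field of $\C[[Q]]$. Let $\mathcal O=\mathbb K[[\lambda,\tau]]$, with maximal ideal $\mathfrak m$.

\begin{proposition}\label{prop:flow}
There are $\xi^1,\dots,\xi^r\in\mathcal O$ such that the derivation $\delta=\partial_\lambda+\sum_j\xi^j\partial_j$ satisfies
\[
\delta\widetilde D=-2\Big(\sum_j\partial_j\xi^j\Big)\widetilde D .
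\]
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the $\mathcal O$-span of the $A_i$. It is the algebra of multiplication operators of a commutative unital algebra, so it is its own commutant.

Let $S=S_0+zS_1+\cdots$ be the matrix with columns $\mathbb S_+\tilde a_j$. Parts (a) and (b) of Theorem \ref{thm:shift} give
\[
z\,\partial_iS+A_i(\lambda)S=S\,A_i(\lambda-z).
\]
The terms of order $0$ and $1$ in $z$ are
\[
[A_i,S_0]=0,\qquad \partial_iS_0+[A_i,S_1]=-S_0\,\partial_\lambda A_i .
\]
The first equation says that $S_0\in\mathcal A$. By part (c), $S_0$ is invertible over $\mathcal O$. Multiply the second equation by $PS_0^{-1}$, where $P\in\mathcal A$, and take the trace. The commutator drops out, because $PS_0^{-1}$ commutes with $A_i$. We obtain
\begin{equation}\label{eq:trace}
\tr(P\,\partial_\lambda A_i)=-\tr(PS_0^{-1}\partial_iS_0).
\end{equation}

Next we construct a logarithm of $S_0$. Let $c(x)\in\mathbb K[x]$ be the characteristic polynomial of $S_0$ modulo $\mathfrak m$. Its roots are nonzero, and $c(S_0)\equiv0$ modulo $\mathfrak m$. By the Chinese remainder theorem, there are polynomials $f_k\in\mathbb K[x]$ which agree with the Taylor series of $\log(x/s)$ modulo $c^{k+1}$ at every root $s$ of $c$. They satisfy
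\[
f_{k+1}\equiv f_k,\qquad xf_k'\equiv1\pmod{c^k}.
\]
So $f_k(S_0)$ converges $\mathfrak m$-adically to some $\ell\in\mathcal A$, and $f'_k(S_0)$ converges to $S_0^{-1}$. Since $P$ commutes with $S_0$, we have $\tr(P\,\partial_if_k(S_0))=\tr(Pf_k'(S_0)\,\partial_iS_0)$. Passing to the limit and using \eqref{eq:trace} gives
\[
\tr\big(P(\partial_\lambda A_i+\partial_i\ell)\big)=0 .
\]

Write $\ell=\sum_j\xi^jA_j$. By \eqref{eq:flat}, the last equation becomes
\[
\tr(P\,\delta A_i)=-\sum_j(\partial_i\xi^j)\tr(PA_j)\qquad\text{for all }P\in\mathcal A.
\]
Let $g=(\tr(A_iA_j))$ and $\Xi=(\partial_i\xi^j)$. Taking for $P$ each of the $A_j$, we find $\delta g=-\Xi g-g\,\Xi^{\mathsf T}$. Hence $\delta\det g=-2\tr(\Xi)\det g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semisimple}]
By the localization theorem, $H^*_{\C^\times}(M;\C)\otimes_{\C[\lambda]}\C(\lambda)$ is a product of copies of $\C(\lambda)$, one for each fixed point. So $\widetilde D|_{Q=0}\neq0$, and $\widetilde D$ is nonzero in $\mathcal O$. Write $\widetilde D=\lambda^kD_0$, where $\lambda$ does not divide $D_0$. If $k\geq1$, then
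\[
\delta\widetilde D\equiv k\lambda^{k-1}D_0\not\equiv0\pmod{\lambda^k},
\]
which contradicts Proposition \ref{prop:flow}. So $k=0$ and $D\neq0$.
\end{proof}

We now restore the positivity hypothesis and transfer semisimplicity to the algebra $A$ of \eqref{eq:product}. Put $h=\sum_ja_j*a^j$ and $\rho=r(r+1)/2$. Index the factors of $A^{\otimes(r+1)}$ by $0,\dots,r$. Let $h_i$ denote $h$ placed in the $i$th factor, and let $\Delta_{ij}$ denote $\Delta$ placed in the $i$th and $j$th factors. Let $D_A\in B$ be the discriminant of $A$ in the basis $a_1,\dots,a_r$.

\begin{lemma}\label{lem:algebra}
There are $b$ and $L$ such that, for all sufficiently large primes $p$:
\begin{enumerate}
\item[(a)] $D_A^{\rho}\neq0$ in $B$;
\item[(b)] $h$ divides $D_A$ in $A$;
\item[(c)] $\prod_{i<j}(h_i-\Delta_{ij})=0$ in $A^{\otimes(r+1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_\Z\subset\Lambda_\Q$ be the Novikov rings of series $\sum n_cT^c$, with nonnegative exponents tending to infinity and with integer or rational coefficients. Substituting $Q^d=T^{\omega(d)}$ defines big quantum cohomology over the domain $\Lambda_\Q[[\tau]]$.

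We check that $D$ remains nonzero. By the divisor equation,
\[
D=\sum_dQ^de^{d\cdot\tau'}D_d(\tau''),
\]
where $\tau'$ is the part of $\tau$ of degree two and $\tau''$ is the part of higher degree. Only finitely many effective classes have a given area, and their exponentials $e^{d\cdot\tau'}$ are linearly independent. So the substitution causes no cancellation.

Choose a monomial $T^c\prod_j(\tau^j)^{\kappa_j}$ with nonzero coefficient in $D^\rho$. It involves only classes of positive degree. Let $b$ consist of $\kappa_j$ copies of $a_j$ for each $j$, and let $L>c$. Consider the homomorphism
\[
\Lambda_\Q[[\tau]]\to\Lambda_\Q[\epsilon_1,\dots,\epsilon_m]/(\epsilon_i^2),\qquad\tau\mapsto\sum_i\epsilon_ib_i .
\]
It turns the big quantum product into the product given by formula \eqref{eq:product}. The resulting algebra is defined over the subring $\Lambda_\Z[\epsilon_1,\dots,\epsilon_m]/(\epsilon_i^2)$, and $A$ is its reduction modulo $p$ and $T^L$.

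In the image of $D^\rho$, the coefficient of $T^c\epsilon_1\cdots\epsilon_m$ is $\prod\kappa_j!$ times the chosen coefficient. It is thus a nonzero integer. This proves (a) for every $p$ not dividing that integer.

For (b), note that the trace of multiplication by $\alpha$ is $(h,\alpha)$. The Poincar\'e pairing is unimodular, so $D_A=\pm\det(h*)$. Now apply the Cayley--Hamilton theorem.

It suffices to prove (c) over $\Lambda_\Q[[\tau]]$, and hence over an algebraic closure of its fraction field. There the algebra has a basis of orthogonal idempotents $e_1,\dots,e_r$. With $\eta_k=(e_k,1)$ we have
\[
\Delta=\sum_k\eta_k^{-1}e_k\otimes e_k,\qquad h=\sum_k\eta_k^{-1}e_k .
\]
In any tensor $e_{k_0}\otimes\dots\otimes e_{k_r}$, two indices $k_i$ and $k_j$ coincide. The factor $h_i-\Delta_{ij}$ annihilates this tensor. Since these tensors sum to the unit, the product vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
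Take $b$ and $L$ from Lemma \ref{lem:algebra}. Let $p$ be an odd prime, large enough for that lemma and for Proposition \ref{prop:module}. Suppose that $\phi$ has no point of minimal period $p$, so that $\Fix\phi^p=\Fix\phi$.

The Smith inequality for local Floer homology \cite{CG,SZ} and the universal coefficient theorem give, for each fixed point $x$,
\[
\dim\HF(\phi^p,x;\F_p)\geq\dim\HF(\phi,x;\F_p)\geq\dim\HF(\phi,x;\Q).
\]
So $\bigoplus_x\HF(\phi^p,x;\F_p)$ has dimension greater than $r$. By the Lefschetz formula its Euler characteristic is $r$. Its even part therefore has dimension greater than $r$, and the module $V$ of Proposition \ref{prop:module} has distinct basis elements $v_0,\dots,v_r$. Put
\[
w=\sum_{\sigma\in\mathfrak S_{r+1}}\operatorname{sgn}(\sigma)\,v_{\sigma(0)}\otimes\dots\otimes v_{\sigma(r)}\in V^{\otimes(r+1)}.
\]

Exchanging two factors changes the sign of $w$. Proposition \ref{prop:module} thus gives $\Delta_{ij}w=-\Delta_{ij}w$, and so $\Delta_{ij}w=0$ for all $i<j$. The algebra $A^{\otimes(r+1)}$ is commutative, so Lemma \ref{lem:algebra}(c) yields
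\[
\Big(\prod_{i<j}h_i\Big)w=0 .
\]
The product has $\rho$ factors, and part (b) of the lemma gives $D_A^\rho\,w=0$. The coefficient of $v_0\otimes\dots\otimes v_r$ in $w$ is $1$. Hence $D_A^\rho=0$, which contradicts part (a).
\end{proof}

\begin{remark}
We have not proved the Hofer--Zehnder conjecture for all closed symplectic manifolds, nor for all those with a Hamiltonian circle action with isolated fixed points. Two restrictions separate Theorem \ref{thm:main} from the latter statement. Projectivity is used to quote Theorem \ref{thm:shift}, and positivity is used to obtain integer counts in Section 2. We expect the first to be removable once shift operators for the big product are constructed in the symplectic category. As for the second, $b$ and $L$ are chosen before $p$, so the sphere bubbles that occur have automorphism groups of order bounded independently of $p$. This suggests that a virtual version of Lemma \ref{lem:localization} holds for large $p$, but we have not carried this out.
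\end{remark}

\end{document}
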